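\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}

\title{An \texorpdfstring{$\widetilde{O}(n^{1/4})$}{O\textasciitilde(n\textasciicircum(1/4))}-Approximation for the Steiner \texorpdfstring{$k$}{k}-Forest and Dial-a-Ride Problems}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Approximating Steiner $k$-Forest and Dial-a-Ride}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Approximation algorithms analysis}
\keywords{Steiner $k$-Forest, Dial-a-Ride, LP rounding, derandomization}

\usepackage{xspace}

\newcommand{\kf}{\textnormal{\textsc{$k$-Forest}}\xspace}
\newcommand{\dar}{\textnormal{\textsc{Dial-a-Ride}}\xspace}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\nolinenumbers
\hideLIPIcs

\begin{document}

\maketitle

\begin{abstract}
In the \emph{Steiner $k$-Forest} problem (\kf), one is given a graph with $n$ vertices and edge costs, together with a list of vertex pairs, and looks for a cheapest subgraph that connects at least $k$ of the pairs. In terms of $n$, the best known approximation ratio has been $\widetilde{O}(\sqrt{n})$ since 2007. A smaller exponent was known only for nearly uniform costs, namely about $0.448$ for unit costs.

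We break the square-root barrier for arbitrary costs, with a deterministic polynomial-time $O(n^{1/4}\log^3 n\log^3 (2k))$-approximation algorithm. As a consequence, the approximation ratio of the non-preemptive \dar problem also drops from $\widetilde{O}(\sqrt{n})$ to $\widetilde{O}(n^{1/4})$.

The algorithm adapts the square-root rounding that has been used to cover requirements by pairs of vertices. It samples entire trees in place of single vertices, and it does so at a distance scale where the demands of an optimal solution form a graph of large minimum degree.
\end{abstract}

\section{Introduction}

This paper concerns the \emph{Steiner $k$-Forest} problem, or \kf for short. An instance consists of an undirected graph $G$ with $n$ vertices and nonnegative edge costs, a list $D$ of vertex pairs called \emph{demands}, and an integer $k\le |D|$. The task is to find a minimum-cost subgraph that connects the two endpoints of at least $k$ demands.

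Hajiaghayi and Jain~\cite{HJ06} introduced the problem as the partial-coverage version of Steiner Forest: a network provider that has to serve only $k$ of its customers may choose which ones. It is also the central subroutine for \dar, in which a vehicle of bounded capacity carries objects between given points of a metric space, and one has to decide which objects should travel together.

The freedom to choose the demands appears to make the problem much harder than Steiner Forest. In 2007, Gupta, Hajiaghayi, Nagarajan, and Ravi~\cite{GHNR10} obtained the ratios $\widetilde{O}(\sqrt{n})$ and $O(\sqrt{k})$. Dinitz, Kortsarz, and Nutov~\cite{DKN17} later went below $\sqrt{n}$ when the costs are nearly uniform. To our knowledge, it has remained open whether a ratio of $O(n^{1/2-\delta})$, for some constant $\delta>0$, can be achieved for arbitrary costs, both for \kf and for \dar.

\subparagraph*{Our results.}
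We answer both questions in the affirmative. For \kf we give a deterministic polynomial-time $O(n^{1/4}\log^3 n\log^3(2k))$-approximation algorithm (\Cref{thm:main}). This halves the exponent for arbitrary costs, and it also improves on the ratio of about $n^{0.448}$ that was known for unit costs~\cite{DKN17}. An $\widetilde{O}(n^{1/4})$-approximation for \dar follows (\Cref{cor:dar}).

Our starting point is the algorithm of Bil\`o, Colli, and Leucci~\cite{BCL26} for the Monitoring Edge-Geodetic Set problem, which builds on the \textsc{Min-Rep} algorithm of Charikar, Hajiaghayi, and Karloff~\cite{CHK11}. That algorithm solves a linear program with a variable $x_v$ for each vertex and with variables for the pairs that can act as witnesses. It picks each vertex with probability about $\sqrt{x_v}$, so that a pair survives with probability at least its fractional value. A bipartite structure leads to an exact product formula, which is used to remove the randomness, and a second algorithm takes over when the optimum is small.

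Independent choices of vertices do not work for \kf, since scattered vertices can be expensive to connect. We therefore write $x$ as a distribution over cheap trees and draw $\beta$ trees from it. The cost then grows by a factor of at most $\beta$ with certainty, and every vertex with $x_v\ge\beta^{-2}$ is still reached with probability $\Omega(\sqrt{x_v})$. This leads to the exponent $1/3$ (\Cref{rem:third}). Two further steps bring it down to $1/4$. First, we show that either the instance can be solved well by dynamic programming, or at some distance scale the demands of the optimum form a graph of minimum degree $\beta$. Second, we show that whenever the rounding fails on such a graph, it succeeds after conditioning on a single vertex.

We do not claim that the exponent $1/4$ is optimal, and we do not improve the $O(\sqrt{k})$ bound, which remains preferable for $k\le\sqrt{n}$.

\subparagraph*{Related work.}
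When all demands share an endpoint, \kf is essentially the rooted $k$-MST problem, which has a $2$-approximation~\cite{Garg05}. When $k=|D|$ it is Steiner Forest, which has constant-factor approximations as well~\cite{AKR95}. The first sublinear ratio for the general case, $\widetilde{O}(\min\{n^{2/3},\sqrt{|D|}\})$, is due to Segev and Segev~\cite{SS10}.

On a star with unit costs, \kf becomes the Smallest $k$-Edge Subgraph problem, the minimization counterpart of Densest $k$-Subgraph~\cite{HJ06}. The best known ratio for this special case is $O(n^{3-2\sqrt{2}+\varepsilon})$, where $3-2\sqrt2\approx0.172$. Chlamt\'a\v{c}, Dinitz, and Krauthgamer~\cite{CDK12} obtained this ratio and showed that its exponent is optimal under a hypothesis on planted dense subgraphs. Under that hypothesis, the best exponent for \kf now lies between $0.171$ and $0.25$.

For \dar with capacity $\kappa$, Charikar and Raghavachari~\cite{CR98} gave an $\widetilde{O}(\sqrt{\kappa})$-approximation. The bound $\widetilde{O}(\min\{\sqrt{n},\sqrt{\kappa}\})$ of~\cite{GHNR10} comes from a reduction to \kf, which we use unchanged.

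Two more of our ingredients have known ancestors. Fixing a vertex of the optimum and examining its neighborhood goes back to Feige, Kortsarz, and Peleg~\cite{FKP01}, and it was carried out with lifted linear programs in~\cite{BCCFV10,CDK12}. Treating a demand as a single point of a product space is the idea behind the $O(\sqrt{k})$-approximation of~\cite{GHNR10}.

\subparagraph*{Paper organization.}
\Cref{sec:prelim} fixes the notation and states two standard tools. \Cref{sec:rounding} proves the rounding theorem, in a form that does not refer to trees. \Cref{sec:scale} finds the distance scale at which that theorem applies. \Cref{sec:algorithm} combines the two into the algorithm for \kf, and \Cref{sec:dar} derives the bound for \dar.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are binary, and $\widetilde{O}(\cdot)$ hides factors that are polylogarithmic in $n$ and in the number of demands. The cost of a subgraph $F$ is $c(F)$, and $d_G$ is the shortest-path distance in $G$. The list $D$ is given explicitly and may contain repetitions. We order the two endpoints of each demand arbitrarily. We may assume that $G$ is connected, that all costs are positive, that $k\ge1$, and that the endpoints of each demand are distinct.\footnote{Contract the edges of cost zero and delete the demands whose endpoints coincide, lowering $k$ accordingly. Join different components by edges that are too expensive to appear in a solution within the claimed ratio.}

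\subparagraph*{Tree embeddings.}
A \emph{hierarchically separated tree} (HST) is a rooted tree in which all leaves have level $0$, and each non-root node of level $i$ is joined to its parent, of level $i+1$, by an edge of cost $2^i$.

\begin{theorem}[\cite{FRT04,CCGGP98}]
\label{thm:frt}
Given $G$, one can compute in deterministic polynomial time a probability distribution over polynomially many trees $T$ with leaf set $V(G)$, each of which is an HST up to a scaling of its costs, with the following properties. For all $u,v\in V(G)$, we have $d_T(u,v)\ge d_G(u,v)$ for every $T$, and $\E[d_T(u,v)]=O(\log n)\cdot d_G(u,v)$.
\end{theorem}

\subparagraph*{Linear programming.}
We use the following consequences of the ellipsoid method.

\begin{theorem}[{\cite[Chapter 6]{GLS88}}]
\label{thm:gls}
Let $\cP$ be a $0/1$ polytope over which linear functions can be maximized in polynomial time. Then one can, in polynomial time, solve the separation problem for $\cP$ and write any given rational point of $\cP$ as a convex combination of polynomially many vertices of $\cP$. Moreover, a system of linear inequalities can be solved in polynomial time if each inequality has polynomial encoding length and the system has a polynomial-time separation algorithm.
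\end{theorem}

\section{Square-Root Rounding over Cheap Sets}
\label{sec:rounding}

Throughout this section, $H=(A\cup B,E)$ is a simple bipartite graph and $V=A\cup B$. Some subsets of $V$ are declared \emph{cheap}. We assume that the cheap sets form a nonempty family that is closed under taking subsets, and that a cheap set of maximum weight can be found in polynomial time for any rational vertex weights. Let $\beta\ge2$ be a power of two, polynomially bounded in the input size, such that
\[
  \beta^4\ge |V|.
\]
For an integer $N\ge1$, an \emph{$N$-core} is a subgraph of $H$ that has exactly $N$ edges, minimum degree at least $\beta$, and a cheap vertex set. Assuming that an $N$-core exists, we will find an integer $t\le\beta$ and $2t$ cheap sets whose union induces roughly $tN/\beta$ edges.

\subparagraph*{Algorithm description.}
Let $\cP\subseteq[0,1]^V$ be the convex hull of the incidence vectors of the cheap sets. For $\lambda\ge0$, let $\cQ(\lambda)$ be the set of pairs $(x,y)\in\mathbb{R}^V\times\mathbb{R}^E$ that satisfy
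\begin{align}
  &x\in\lambda\cP, \label{eq:cheap}\\
  &0\le y_{uv}\le\min\{x_u,x_v\} &&\forall\, uv\in E, \label{eq:witness}\\
  &\textstyle\sum_{v\,:\,uv\in E}y_{uv}\ge\beta x_u &&\forall\, u\in V. \label{eq:degree}
\end{align}
Our linear program has one pair $(x,y)$ that describes the core. For each $z\in V$ it has a further pair $(x^z,y^z)$ that describes the core in the event that it contains $z$. The constraints are
\begin{align}
  &(x,y)\in\cQ(1), \qquad \textstyle\sum_{e\in E}y_e=N, \label{eq:main}\\
  &(x^z,y^z)\in\cQ(x_z), \qquad x^z_z=x_z &&\forall\, z\in V, \label{eq:lift}\\
  &y^z_{zu}=y_{zu} &&\forall\, z\in V,\ zu\in E. \label{eq:consistent}
\end{align}

\begin{lemma}
\label{lem:lp}
If $H$ has an $N$-core, then a solution of \eqref{eq:main}--\eqref{eq:consistent} exists and can be found in polynomial time.
\end{lemma}
\begin{proof}
Let $x$ and $y$ be the incidence vectors of the vertices and of the edges of an $N$-core, and set $(x^z,y^z)=x_z\cdot(x,y)$. Then \eqref{eq:main} and \eqref{eq:lift} hold. Constraint \eqref{eq:consistent} holds because $y_{zu}=1$ implies $x_z=1$.

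The only constraints that are not listed explicitly are $x\in\cP$ and $x^z\in x_z\cP$. The first can be separated by \Cref{thm:gls}. The second is equivalent to the inequalities $0\le x^z_u\le x_z$ for all $u$, together with $\langle a,x^z\rangle\le b\,x_z$ for each inequality $\langle a,\xi\rangle\le b$ in a description of $\cP$. Suppose that the former hold. If $x_z=0$, then $x^z=0$ and the latter hold too. If $x_z>0$, we separate $x^z/x_z$ from $\cP$. The claim now follows from \Cref{thm:gls}.
\end{proof}

Fix a solution. The \emph{candidates} are the vector $x$ and the vectors $x^z/x_z$ with $x_z>0$. Note that $(x^z/x_z,\,y^z/x_z)\in\cQ(1)$, so every candidate lies in $\cP$. By \Cref{thm:gls}, for each candidate $\xi$ we can compute a distribution, supported on polynomially many cheap sets, in which each vertex $v$ appears with probability $\xi_v$.

For every candidate $\xi$ and every $t\in\{1,2,4,\dots,\beta\}$, the algorithm draws $2t$ cheap sets independently from this distribution. An edge $uv$ with $u\in A$ and $v\in B$ is \emph{hit} if $u$ lies in one of the first $t$ sets and $v$ lies in one of the last $t$ sets. Every edge that is hit is induced by the union of the $2t$ sets.

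\subparagraph*{Algorithm analysis.}
Define
\[
  p_t(s)=\min\{1,ts\}
  \qquad\text{and}\qquad
  \Phi_t(\xi)=\sum_{uv\in E}p_t(\xi_u)\,p_t(\xi_v).
\]
We have $p_\beta(s)\ge\sqrt{s}$ for $\beta^{-2}\le s\le1$, which is the link with square-root rounding.

\begin{lemma}
\label{lem:sampling}
For given $\xi$ and $t$, the expected number of edges that are hit is at least $\Phi_t(\xi)/4$.
\end{lemma}
\begin{proof}
A vertex $u$ lies in at least one of $t$ independent draws with probability $1-(1-\xi_u)^t\ge1-e^{-t\xi_u}\ge p_t(\xi_u)/2$. The two endpoints of an edge are tested against disjoint groups of draws, so the two events are independent.
\end{proof}

It remains to find $\xi$ and $t$ for which $\Phi_t(\xi)$ is large. Write each edge as $uv$ with $x_u\ge x_v$, breaking ties in a fixed way, and call $v$ its \emph{lower endpoint}. The edge is
\begin{itemize}
  \item \emph{light} if $x_u<\beta^{-3}$;
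  \item \emph{tight} if $\beta^{-3}\le x_u<\beta^{-2}$ and $y_{uv}\ge x_v/\beta$;
  \item \emph{regular} otherwise.
\end{itemize}
Regular edges are handled by the candidate $x$ itself.

\begin{lemma}
\label{lem:regular}
Every regular edge $uv$ satisfies $p_\beta(x_u)\,p_\beta(x_v)\ge y_{uv}$.
\end{lemma}
\begin{proof}
Let $v$ be the lower endpoint. If $x_v\ge1/\beta$, the product equals $1$. So assume that $x_v<1/\beta$, in which case $p_\beta(x_v)=\beta x_v$.

If $x_u\ge\beta^{-2}$, then $p_\beta(x_u)\ge1/\beta$, and the product is at least $x_v\ge y_{uv}$. Otherwise, since the edge is neither light nor tight, we have $x_u\ge\beta^{-3}$ and $y_{uv}<x_v/\beta$. Then $p_\beta(x_u)\ge\beta^{-2}$, and the product is at least $x_v/\beta>y_{uv}$.
\end{proof}

For the other two classes we use the remaining candidates. Given $(\xi,\eta)\in\cQ(1)$, call a vertex $u$ \emph{heavy} if $\xi_u\ge1/\beta$. Let $Y(\xi,\eta)$ be the sum of $\eta_e$ over the edges $e$ that have at least one heavy endpoint.

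\begin{lemma}
\label{lem:heavy}
For every $(\xi,\eta)\in\cQ(1)$ there is $t\in\{1,2,4,\dots,\beta\}$ such that
\[
  \Phi_t(\xi)\ge\frac{t\cdot Y(\xi,\eta)}{2\log(2\beta)}.
\]
\end{lemma}
\begin{proof}
Consider an edge $uv$ with $\xi_u\ge\xi_v$ and $\xi_u\ge1/\beta$. Assign it to the power of two $t$ for which $1\le t\xi_u<2$. As $1/\beta\le\xi_u\le1$, we have $1\le t\le\beta$. Now $p_t(\xi_u)=1$, and $t\xi_v<2$ gives $p_t(\xi_v)\ge t\xi_v/2\ge t\eta_{uv}/2$.

There are $\log(2\beta)$ possible values of $t$. For one of them, the edges assigned to it have total $\eta$-value at least $Y(\xi,\eta)/\log(2\beta)$. Summing the above bound over these edges proves the claim.
\end{proof}

\begin{lemma}
\label{lem:conditioning}
Suppose that the light edges, or the tight edges, have total $y$-value at least $N/3$. Then there is a vertex $z$ with $x_z>0$ and $Y(x^z/x_z,\,y^z/x_z)\ge N/(3\beta)$.
\end{lemma}
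\begin{proof}
Let $E'$ be the class in question. Set $\theta=\beta^{-3}$ if $E'$ consists of the light edges, and $\theta=\beta^{-2}$ if it consists of the tight edges. Charge the value $y_e$ of each $e\in E'$ to its lower endpoint. A vertex $z$ that receives a positive charge satisfies $0<x_z<\theta$. Hence the $x$-values of all such vertices add up to at most $|V|\theta\le\beta^4\theta$, and one of them receives a charge of at least $x_z N/(3\beta^4\theta)$.

Fix this vertex $z$, let $(\xi,\eta)=(x^z/x_z,\,y^z/x_z)$, and let $U$ be the set of the other endpoints of the edges charged to $z$. By \eqref{eq:consistent},
\begin{equation}
\label{eq:charge}
  \sum_{u\in U}\eta_{zu}=\sum_{u\in U}\frac{y_{zu}}{x_z}\ge\frac{N}{3\beta^4\theta}.
\end{equation}

Suppose first that $E'$ consists of the light edges. The right-hand side of \eqref{eq:charge} is then $N/(3\beta)$. By \eqref{eq:lift} we have $\xi_z=1$, so $z$ is heavy and all the edges in \eqref{eq:charge} count towards $Y(\xi,\eta)$.

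Suppose now that $E'$ consists of the tight edges. The right-hand side of \eqref{eq:charge} is then $N/(3\beta^2)$. Every $u\in U$ is heavy, because $z$ is the lower endpoint of the tight edge $zu$, and so $\xi_u\ge\eta_{zu}=y_{zu}/x_z\ge1/\beta$. The set $U$ lies on one side of $H$, so no edge has both endpoints in $U$. Applying \eqref{eq:degree} and \eqref{eq:witness} to $(\xi,\eta)$, we obtain
\[
  Y(\xi,\eta)\ge\sum_{u\in U}\ \sum_{v\,:\,uv\in E}\eta_{uv}
  \ge\beta\sum_{u\in U}\xi_u
  \ge\beta\sum_{u\in U}\eta_{zu}
  \ge\frac{N}{3\beta}. \qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:candidate}
There are a candidate $\xi$ and a value $t\in\{1,2,4,\dots,\beta\}$ such that $\Phi_t(\xi)\ge tN/(6\beta\log(2\beta))$.
\end{corollary}
\begin{proof}
By \eqref{eq:main}, one of the three classes has total $y$-value at least $N/3$. If the regular edges do, \Cref{lem:regular} gives $\Phi_\beta(x)\ge N/3$, and we take $\xi=x$ and $t=\beta$. Otherwise we apply \Cref{lem:conditioning} and then \Cref{lem:heavy}.
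\end{proof}

\subparagraph*{Derandomization.}
A pair $(\xi,t)$ as in \Cref{cor:candidate} is found by evaluating $\Phi_t(\xi)$ for all choices. We then fix the $2t$ draws one after the other.

Suppose that some draws have been fixed, and that $t'$ of the first $t$ draws are still open. A vertex $u\in A$ lies in one of the first $t$ sets with conditional probability $1$ if a fixed set of that group contains it, and with conditional probability $1-(1-\xi_u)^{t'}$ otherwise. The analogous formula holds for $v\in B$ and the last $t$ draws. The conditional probability that $uv$ is hit is the product of these two numbers.

The conditional expectation of the number of edges that are hit can therefore be computed exactly. Each draw has polynomially many outcomes, and we choose one that does not decrease this expectation. Together with \Cref{lem:lp,lem:sampling}, this proves the following.

\begin{theorem}
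\label{thm:rounding}
There is a deterministic polynomial-time algorithm that, given $H$, $\beta$, and $N$ such that $H$ has an $N$-core, returns an integer $1\le t\le\beta$ and $2t$ cheap sets whose union induces at least $tN/(24\beta\log(2\beta))$ edges.
\end{theorem}

\begin{remark}
\label{rem:third}
The minimum degree is used only for the tight edges. If we drop it, along with \eqref{eq:degree}, the conclusion still holds under the stronger assumption $\beta^3\ge|V|$. Indeed, \Cref{lem:regular} covers all edges with an endpoint of value at least $\beta^{-2}$, and the remaining edges can be treated like the light ones, with $\theta=\beta^{-2}$. This is the counterpart of the cube-root trade-off in~\cite{CHK11,BCL26}.
\end{remark}

\section{Finding a Scale with Large Degrees}
\label{sec:scale}

The demands of an optimal solution need not form a graph of large degree; they may even form a matching. In this section we group nearby vertices until the degrees become large. The main point is that, up to that scale, each pair of groups can afford its own copy of the edges that it needs.

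From now on, $\beta$ is the smallest power of two with $\beta^4\ge2n$. In a tree with root $r$, a \emph{rooted subtree} is a connected subgraph that contains $r$. It \emph{serves} a demand if it contains both of its endpoints. A \emph{normal instance} $(T,D,\tau,m)$ consists of
\begin{itemize}
  \item an HST $T$ with root $r$, at most $n$ leaves, and height $h\le\log(4n)$;
  \item a list $D$ of demands between leaves of $T$, whose two endpoints may now coincide;
  \item positive integers $\tau\le2n$ and $m\le|D|$.
\end{itemize}
The instance is \emph{feasible} if some rooted subtree $T^*$ of cost at most $\tau$ serves at least $m$ demands. We set
\[
  \Lambda=\lceil\log(4n)\rceil\cdot\lceil\log(2m)\rceil
  \qquad\text{and}\qquad
  C=16\Lambda\beta\tau .
\]

\subparagraph*{Cells and gadgets.}
A \emph{cell} of level $i$ is an ordered pair $(a,b)$ of nodes of level $i$. It \emph{holds} the demands whose first endpoint descends from $a$ and whose second endpoint descends from $b$. Distinct cells of the same level hold disjoint sets of demands.

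The cells form a tree $T^\times$ with root $(r,r)$. The parent of a cell $(a,b)$ of level $i<h$ is the pair formed by the parents of $a$ and $b$. We give this edge of $T^\times$ cost $2^{i+1}$, which is the total cost of the two corresponding edges of $T$.

A \emph{$w$-gadget} for a cell $\sigma$ is a subtree of $T^\times$ whose highest node is $\sigma$ and whose cells of level $0$ hold at least $w$ demands in total. Let $g(\sigma,w)$ be the minimum cost of a $w$-gadget for $\sigma$, or $\infty$ if there is none. These values, and gadgets attaining them, can be computed in polynomial time by the usual knapsack dynamic program on $T^\times$, indexed by the number of demands.

\begin{lemma}
\label{lem:gadget}
Let $F$ be a rooted subtree of $T$ that contains the nodes $a$ and $b$ of a cell $\sigma=(a,b)$ with $g(\sigma,w)<\infty$. By adding edges of total cost at most $g(\sigma,w)$, one can extend $F$ to a rooted subtree that serves at least $w$ of the demands held by $\sigma$.
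\end{lemma}
\begin{proof}
Take a cheapest $w$-gadget for $\sigma$. For each of its edges, add the two corresponding edges of $T$. The first coordinates of the cells of the gadget form a subtree that contains $a$, and the second coordinates form a subtree that contains $b$. Hence the result is a rooted subtree, and it contains both nodes of every level-$0$ cell of the gadget.
\end{proof}

For $0\le i<h$ and positive integers $w$ and $N$, define a simple bipartite graph $H_{i,w,N}$ as follows. Each side is a copy of the set of nodes of level $i$. The first copy of $a$ is adjacent to the second copy of $b$ if and only if
\[
  g((a,b),w)\le 2C/N.
\]
We identify the edges of this graph with the corresponding cells. A set of its vertices is \emph{cheap} if the underlying nodes lie in a rooted subtree of $T$ of cost at most $\tau$.

The assumptions of \Cref{sec:rounding} are met. The graph has at most $2n\le\beta^4$ vertices, and subsets of cheap sets are cheap. To find a cheap set of maximum weight, give each node of level $i$ the sum of the positive parts of the weights of its two copies. Then compute a rooted subtree of maximum weight and of cost at most $\tau$, and keep the copies of its nodes that have positive weight. Since the costs are integers and $\tau\le2n$, this is again a knapsack dynamic program of polynomial size.

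\begin{lemma}
\label{lem:scale}
In a feasible normal instance, at least one of the following holds:
(i) $g((r,r),\lceil m/2\rceil)\le C$; or
(ii) there are a level $i<h$ and positive integers $w$ and $N$ such that $m/(16\Lambda)\le Nw\le m$ and $H_{i,w,N}$ has an $N$-core.
\end{lemma}
\begin{proof}
Choose exactly $m$ demands served by $T^*$ and declare them \emph{alive}. A cell is alive if it holds a demand that is alive. Let $\ell=\lfloor\log m\rfloor+1$, so that $h\ell\le\Lambda$.

We process the levels $i=0,1,\dots,h-1$ in this order. At level $i$, we divide the alive cells into $\ell$ classes, one for each power of two $w\le m$. Class $w$ contains the cells that hold at least $w$ and fewer than $2w$ alive demands. A class is \emph{crowded} if it has more than $8\beta\tau/2^i$ cells. If some crowded class holds at least $m/(2\Lambda)$ alive demands, we stop. Otherwise, we declare all demands held by crowded classes dead and move on to the next level.

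Once level $i$ has been processed without stopping, it has at most $8\ell\beta\tau/2^i$ alive cells, and this number never increases. The edges of $T^\times$ that join these cells to their parents cost at most $16\ell\beta\tau$ in total. Consequently, the following holds at all times:
\begin{quote}
$(\ast)$ the parent edges of the alive cells of all fully processed levels have total cost at most $16h\ell\beta\tau\le C$.
\end{quote}

Suppose that we never stop. Each of the at most $h\ell$ crowded classes kills fewer than $m/(2\Lambda)$ demands, so at least $\lceil m/2\rceil$ demands stay alive. The alive cells form a $\lceil m/2\rceil$-gadget for $(r,r)$, and $(\ast)$ gives (i).

Suppose instead that we stop at level $i$ because of class $w$, and let $M$ be the number of cells in this class. Then
\[
  M>\frac{8\beta\tau}{2^i}
  \qquad\text{and}\qquad
  \frac{m}{4\Lambda}\le Mw\le m.
\]
For each cell $\sigma$ of the class, $\sigma$ and its alive descendants form a $w$-gadget. These gadgets are disjoint, so by $(\ast)$ the values $g(\sigma,w)$ add up to at most $C$. Hence at least $M/2$ cells of the class satisfy $g(\sigma,w)\le2C/M$. View these cells as the edges of a bipartite graph $K$ on two copies of the nodes of level $i$, without isolated vertices.

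Both nodes of an alive cell belong to $T^*$, so $V(K)$ is cheap. Every node of $T^*$ of level $i$ has a parent edge of cost $2^i$ in $T^*$. Thus there are at most $\tau/2^i$ such nodes, and
\[
  |V(K)|\le\frac{2\tau}{2^i}<\frac{M}{4\beta}.
\]
Repeatedly delete from $K$ a vertex of degree less than $\beta$. This removes fewer than $M/4$ edges in total. What remains has minimum degree at least $\beta$, and its number $N$ of edges satisfies $M/4\le N\le M$. Since $2C/M\le2C/N$, it is a subgraph of $H_{i,w,N}$, and therefore an $N$-core. Finally, $m/(16\Lambda)\le Mw/4\le Nw\le m$, which gives (ii).
\end{proof}

\section{A polynomial-time \texorpdfstring{$\widetilde{O}(n^{1/4})$}{O\textasciitilde(n\textasciicircum(1/4))}-Approximation Algorithm for \texorpdfstring{\kf}{k-Forest}}
\label{sec:algorithm}

The algorithm is greedy: it repeatedly buys a subgraph whose cost per connected demand is small. We first show how to find such a subgraph in a normal instance, and then in an arbitrary HST. In both lemmas the algorithm tries polynomially many guesses. It ignores those for which a subroutine fails or no demand is connected, and among the resulting subgraphs it returns one that minimizes the left-hand side of the claimed inequality.

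\begin{lemma}
\label{lem:normal}
Given a feasible normal instance, one can find in deterministic polynomial time a rooted subtree $F$ that serves $q\ge1$ demands and satisfies
\[
  \frac{c(F)+\tau}{\min\{q,m\}}=O(\beta\Lambda^2)\cdot\frac{\tau}{m}.
\]
\end{lemma}
\begin{proof}
We guess which case of \Cref{lem:scale} applies. In case (i), \Cref{lem:gadget} extends the single node $r$ to a rooted subtree of cost at most $C$ that serves at least $m/2$ demands. The left-hand side is then at most $2(C+\tau)/m=O(\beta\Lambda)\cdot\tau/m$.

In case (ii) we also guess $i$, $w$, and $N$, and we apply \Cref{thm:rounding} to $H_{i,w,N}$. It returns $t\le\beta$ and $2t$ cheap sets. The paths from $r$ to the nodes underlying these sets form a rooted subtree $F_0$ of cost at most $2t\tau$. Select $N'$ of the cells induced by the union of the cheap sets, where $N'$ is the smaller of $N$ and the number of induced cells. Since $t\le\beta$, we have
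\[
  \frac{tN}{24\beta\log(2\beta)}\le N'\le N.
\]
Both nodes of every selected cell lie in $F_0$. Apply \Cref{lem:gadget} to each selected cell, at a cost of at most $2C/N$ per cell, and let $F$ be the result.

The selected cells hold disjoint sets of demands, so $q\ge N'w$. Moreover, $N'w\le Nw\le m$. Using $Nw\ge m/(16\Lambda)$, we get
\[
  \frac{c(F)+\tau}{\min\{q,m\}}
  \le\frac{3t\tau+2CN'/N}{N'w}
  \le\frac{72\beta\tau\log(2\beta)+2C}{Nw}
  \le16\Lambda\bigl(72\log(2\beta)+32\Lambda\bigr)\frac{\beta\tau}{m}.
\]
The claim follows because $\log(2\beta)=O(\log n)=O(\Lambda)$.
\end{proof}

\begin{lemma}
\label{lem:density}
Let $T$ be an HST with $n$ leaves, and let $D'$ be a list of demands, each joining two distinct leaves. Suppose that a subgraph of $T$ of cost at most $L$ connects at least $k'\ge1$ of them. Given $T$, $D'$, and $k'$, one can find in deterministic polynomial time a subgraph $F'$ that connects $q\ge1$ demands of $D'$ and satisfies
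\[
  \frac{c(F')}{\min\{q,k'\}}=O\bigl(n^{1/4}\log^2n\,\log^2(2k')\bigr)\cdot\frac{L}{k'}.
\]
\end{lemma}
\begin{proof}
Mark exactly $k'$ demands that are connected by the assumed subgraph. By averaging, one of its components $T^*$ connects $m\ge1$ marked demands and has a cost $\tau^*$ with $\tau^*/m\le L/k'$.

Let $r$ be the highest node of $T^*$ and let $j$ be its level. As $T^*$ contains two leaves of $T$, we have $j\ge1$. Every path from $r$ down to a leaf costs $2^j-1$. The tree $T^*$ contains one of these paths and is contained in the union of at most $n$ of them, so $2^{j-1}\le\tau^*\le n2^j$. Let $\tau$ be the power of two with $\tau^*\le\tau<2\tau^*$. We guess $r$, $m$, and $\tau$, for which there are polynomially many choices.

Let $i_0$ be the smallest nonnegative integer with $2^{i_0}\ge\tau/(2n)$. The bounds $2^{j-1}\le\tau\le2n2^j$ give $0\le j-i_0\le\log(4n)$. Moreover, either $i_0=0$ or $2^{i_0}<\tau/n$. This has two consequences. First, $\tau/2^{i_0}$ is a positive integer, and it is at most $2n$. Second, let $Z$ be the set of all edges that lie below $r$ and below level $i_0$; then $c(Z)\le n(2^{i_0}-1)\le\tau$.

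We now build a normal instance. Take the subtree of $T$ that hangs from $r$, delete its nodes of level less than $i_0$, and divide all costs, as well as $\tau$, by $2^{i_0}$. Keep the demands that have both endpoints below $r$, and replace each endpoint by its ancestor of level $i_0$. What remains of $T^*$ shows that this instance is feasible with target $m$.

Apply \Cref{lem:normal} to it, and let $F'$ be the resulting subtree, viewed in $T$, together with $Z$. Every demand served in the normal instance is connected by $F'$. The inequality of \Cref{lem:normal} is invariant under scaling, and $m\le k'$. Hence
\[
  \frac{c(F')}{\min\{q,k'\}}=O(\beta\Lambda^2)\cdot\frac{\tau}{m}=O(\beta\Lambda^2)\cdot\frac{L}{k'}.
\]
It remains to note that $\beta=O(n^{1/4})$ and $\Lambda=O(\log n\log(2k'))$.
\end{proof}

\subparagraph*{The final approximation algorithm.}
We compute the trees of \Cref{thm:frt}, run the greedy algorithm on each of them, and keep the cheapest of the resulting solutions in $G$.

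\begin{theorem}
\label{thm:main}
\kf with arbitrary nonnegative edge costs can be approximated within a factor of $O(n^{1/4}\log^3n\,\log^3(2k))$ in deterministic polynomial time.
\end{theorem}
\begin{proof}
Let $\OPT$ be the cost of an optimal solution in $G$. For a tree $T$ from \Cref{thm:frt}, replace each edge of this solution by the path of $T$ between its endpoints. The resulting subgraph of $T$ connects at least $k$ demands, and its expected cost is $O(\log n)\cdot\OPT$. So for at least one of the trees its cost is $L=O(\log n)\cdot\OPT$. Fix such a tree $T$.

Start with $D'=D$ and $k'=k$. While $k'>0$, apply \Cref{lem:density}, buy the subgraph $F'$, delete from $D'$ the $q$ demands that it connects, and decrease $k'$ by $q$. At the start of every iteration exactly $k-k'$ demands have been deleted, so the subgraph of cost $L$ still connects at least $k'$ demands of $D'$. Thus the lemma applies, and the iteration costs at most
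\[
  \rho L\cdot\frac{\min\{q,k'\}}{k'},
  \qquad\text{where }\rho=O(n^{1/4}\log^2n\log^2(2k)).
\]
The fraction is at most the sum of $1/s$ over the $\min\{q,k'\}$ largest positive integers $s\le k'$. These ranges of integers are disjoint for different iterations. Hence the union $F$ of all the subgraphs bought connects at least $k$ demands and costs at most $\rho L\sum_{s=1}^k1/s=O(\rho L\log(2k))$.

Finally, for each component of $F$, list the leaves of $T$ that it contains in depth-first order, and join consecutive ones by shortest paths in $G$. Since $d_G\le d_T$, this costs at most $2c(F)$, and it connects every demand connected by $F$. The total cost is $O(\rho\log n\log(2k))\cdot\OPT$.
\end{proof}

If $D$ has no repeated pairs, then $k\le n^2$ and the ratio is $O(n^{1/4}\log^6n)$.

\section{Approximating \texorpdfstring{\dar}{Dial-a-Ride} via \texorpdfstring{\kf}{k-Forest}}
\label{sec:dar}

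An instance of \dar consists of a metric space on $n$ points, a depot, a capacity $\kappa$, and $M$ objects, each with a source and a destination. The goal is a shortest tour from the depot that brings every object from its source to its destination, while carrying at most $\kappa$ objects at any time. The tour must be \emph{non-preemptive}: once an object has been picked up, it stays in the vehicle until it is delivered.

\begin{theorem}[\cite{GHNR10}]
\label{thm:ghnr}
If \kf has a polynomial-time $\rho$-approximation algorithm on instances with $n$ vertices and at most $M$ demands, then \dar with $n$ points and $M$ objects has a polynomial-time $O(\rho\log^2(nM))$-approximation algorithm.
\end{theorem}

Since $k\le M$ in all such instances, \Cref{thm:main} supplies $\rho=O(n^{1/4}\log^6(nM))$.

\begin{corollary}
\label{cor:dar}
In every metric space and for every capacity, non-preemptive \dar has a polynomial-time $O(n^{1/4}\log^8(nM))$-approximation algorithm.
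\end{corollary}

Together with the algorithm of~\cite{CR98}, this gives the ratio $\widetilde{O}(\min\{n^{1/4},\sqrt{\kappa}\})$.

\subparagraph*{Generative AI Disclosure.}
This manuscript, including its proofs, was produced by an AI system. It has not yet been checked by an independent reader.

\end{document}
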